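# No convex planar Sunada pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two convex domains in the Euclidean plane that are isospectral by Sunada's theorem, or equivalently by transplantation between copies of a common tile, are congruent. There is no restriction on the group, the tile, or the number of tiles. So the method that gives convex isospectral domains in the hyperbolic plane gives none in the Euclidean plane.

## 1. Introduction

Kac [12] asked whether a plane domain is determined by its spectrum. Gordon, Webb and Wolpert [9] showed that it is not, by means of Sunada's theorem [16]. Buser, Conway, Doyle and Semmler [1] then gave seventeen families of examples, with proofs by transplantation. They noted that hyperbolic tiles give convex examples (see also [7]), and that they knew of none in the Euclidean plane.

Convex examples exist in Euclidean space of dimension four or more [8]. For the Steklov spectrum, a construction of Sunada's type now gives them in the plane [11]. But Kac's question for convex plane domains is still open [2]. Positive answers cover special shapes, such as triangles [3] and parallelograms [13].

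Every published pair of isospectral connected plane drums comes from Sunada's theorem, so that is the natural place to look for a convex pair. Earlier classifications bound the number of tiles [14] or assume a 2-transitive group [15]. In this note we settle the question for the whole method.

**Theorem.** *If two convex domains in the Euclidean plane form a Sunada pair, then they are congruent.*

This does not prove that one can hear the shape of a convex drum. It shows that a counterexample would need a different mechanism.

Convexity limits the number of tiles that can meet at a point, and so makes certain permutations have only short cycles. A theorem of Guest and Spiga [10] then forces the primitive groups involved to be alternating, symmetric, or very small. Their theorem rests on the classification of finite simple groups, and is the only deep result we use. The plan of splitting a covering into primitive steps and studying their branch cycles goes back to Fried's work on Davenport's problem [4, 5].

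## 2. Transplantation

Let a finite group $G$ act by isometries on a compact connected surface $M$, which may have boundary and cone points. Let $A$ and $B$ be subgroups such that $G/A$ and $G/B$ have the same permutation character. We call $M/A$ and $M/B$ a *Sunada pair*.

This includes any two domains glued from copies of one tile whose gluing permutations are intertwined by an invertible transplantation matrix. In that case $G$ is the group generated by these permutations, and $M$ has one tile for each element of $G$.

From now on $\Omega=M/A$ and $\Omega'=M/B$ are compact convex plane domains, and $X=M/G$. The two permutation actions have the same kernel, which we factor out.

A *quotient* of $\Omega$ is a surface $M/C$ with $A\subset C\subset G$. The elements of $G/C$ are its *sheets*. For $C\subset D$ we call $M/C\to M/D$ a *folding*. It is a local isometry except at finitely many branch points and along finitely many *creases*. These are arcs, lying over the boundary of $M/D$, along which two sheets are folded together. The *group* of the folding is the permutation group induced by $D$ on the fibre $D/C$. The folding is *primitive* if its group is. All that we say about $\Omega$ applies equally to $\Omega'$.

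**Lemma 1.** *Let $Y$ be a quotient of $\Omega$. The creases of $\Omega\to Y$ are chords of $\Omega$. They cut it into convex chambers, and adjacent chambers are mirror images. If $P$ is a chamber, then $Y=P/R$ for a finite group $R$ of rotations of $P$.*

*Proof.* A crease is fixed pointwise by the local isometry exchanging its two sheets, so it is straight. Where creases meet inside $\Omega$ they cut a small disc into equal sectors. The number of sectors is even, since the two sides of the corresponding corner of $Y$ alternate. So creases continue straight on until they reach $\partial\Omega$.

Take two points with the same generic image in $Y$, lying in chambers $P_1$ and $P_2$. The local isometry over $Y$ from one to the other is the restriction of a plane isometry $g$. Lifting paths in the interior of $Y$ shows that $g$ carries $P_1$ onto $P_2$ and commutes with the projection. For adjacent chambers this gives the reflection in their common side. For $P_1=P_2$ it gives the group $R$, which contains no reflection because no crease crosses a chamber. ∎

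Thus $Y$ is a disc with at most one cone point, of angle $360^\circ/|R|$, and $Y$ determines its chamber. The chamber of $X$ is the *tile* $T$. It is the same for $\Omega$ and $\Omega'$.

The group of a folding $Y\to Z$ is generated by the monodromy around the cone point of $Z$, if there is one, and by a *reflection* for each side of $Z$. This reflection is the permutation, of order 1 or 2, that records which sheets are glued along the side.

Call a side of a chamber *sharp* if the angles at both its ends are at most $90^\circ$. By convexity, only a sharp side can be a crease.

**Lemma 2.** *Suppose that the chamber $P$ of $Y$ is neither a rectangle nor a non-obtuse triangle. Then $P$ has at most two sharp sides, and if it has two they are adjacent. If it has none, then $\Omega=P$. If it has any, then $Y=P$. In all cases the group of $\Omega\to Y$ is cyclic or dihedral.*

*Proof.* The boundary of $P$ turns through $360^\circ$ in all. So $P$ has at most three non-obtuse corners, and the first claim follows. A non-trivial rotation of $P$ cannot preserve one side or a pair of adjacent sides. So the group is generated either by one rotation or by two reflections. ∎

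When $P$ has two sharp sides, $\Omega$ consists of consecutive copies of $P$ around their common corner. We call it a *wheel* if the copies close up, and a *fan* otherwise.

Now let $Z$ have a corner of angle $\theta$, whose sides have reflections $s$ and $t$. We call $\rho=st$ the *rotation* at this corner. The points of $Y$ above the corner are the orbits of $\langle s,t\rangle$. A boundary point with $m$ sheets gives one $m$-cycle of $\rho$, and an interior point with $2m$ sheets gives two. Hence

$$\text{every cycle of }\rho\text{ has length at most }180^\circ/\theta. \tag{1}$$

The obtuse corners of $Y$ above this corner correspond exactly to the cycles with $90^\circ<m\theta<180^\circ$.

The permutation character determines the cycle type of every element and the number of orbits of every subgroup. So when $T$ is a polygon we have two facts.

- Quotients that form a Sunada pair have the same area, perimeter and obtuse angles.
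- Above each side of $X$, the domains $\Omega$ and $\Omega'$ have the same number of boundary edges. Above each corner they have the same number of interior vertices, namely the number of cycles of $\rho$ less the number of orbits of $\langle s,t\rangle$. They also have the same number of boundary vertices with any given number of tiles. In particular they have the same angles.

## 3. Gallery of easy cases

If $|A|\le2$, then a generator of $A$ fixes a point of $G/B$. So $A$ and $B$ are conjugate, and the domains are congruent. This happens whenever $G$ is cyclic or dihedral. By Lemma 2 we may therefore assume that $T$ is a rectangle or a non-obtuse triangle. If it is a rectangle, then $\Omega$ and $\Omega'$ are rectangles of equal area and perimeter, and are congruent.

Call the triangles with angles $(60,60,60)$, $(90,45,45)$ and $(90,60,30)$ *lattice triangles*. In this section we treat all other triangles. They have no rotational symmetry, so $X=T$.

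Colour the corners $1,2,3$, with angles $\theta_i$, and put $q_i=\lfloor180^\circ/\theta_i\rfloor$. Since $T$ is not a lattice triangle, $\sum1/q_i>1$. So we may take $(q_1,q_2,q_3)$ to be $(2,2,q)$, or $(2,3,q)$ with $3\le q\le5$. Write $x,y,h$ for the sides $12,13,23$ and for their reflections.

**Type $(2,2,q)$.** By (1), $h$ is central in $G$. So it is either trivial or moves every tile to one with a different vertex of colour 3. In both cases $A\subset\langle x,y\rangle$. The subgroup $A\cap\langle xy\rangle$ is normal in $G$, hence trivial. Thus $|A|\le2$.

In the remaining type, a boundary vertex of colour 1, 2 or 3 has at most two, three or five tiles respectively. We show that the counts at the end of Section 2 determine $\Omega$.

**Wheels and strips.** Suppose that no vertex of colour 1 is interior. Then each tile has at most two neighbours. If there is any interior vertex, $\Omega$ is the wheel around it.

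Otherwise the tiles form a path. Its edges spell a word in which $h$ alternates with letters from $\{x,y\}$. The subword $hxh$ would put four tiles at a vertex of colour 2, so $x$ can only be the first or last letter. Such a word is determined up to reversal by the number of times each letter occurs.

Now suppose that some vertex of colour 1 is interior. Then $\theta_1=90^\circ$, $45^\circ<\theta_2<60^\circ$ and $30^\circ<\theta_3<45^\circ$. No vertex of colour 2 is interior, and one of colour 3 can be interior only if $\theta_3=36^\circ$.

**Capped pentagons.** If a vertex of colour 3 is interior, its ten tiles form a regular pentagon with corners of colour 2. Across each side lies either nothing or a cap of two tiles. A cap brings the corners at both its ends up to three tiles. So nothing is attached to a cap, and no two caps are adjacent. The number of tiles therefore determines $\Omega$.

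**Rhombi with arms.** If no vertex of colour 3 is interior, start from the rhombus of four tiles around an interior vertex of colour 1. At each of its two corners of colour 2, at most one side is glued to a further tile. Going outward from that side, the bounds two, three and five allow only the successive crossings $h,y,h,x$, and then nothing more. So $\Omega$ is the rhombus with two arms, each of length between 0 and 4.

Let $n_j$ be the number of arms of length at least $j$. The numbers of glued edges labelled $y$, $x$ and $h$ give $n_2$, $n_4$ and $n_1+n_3$. The number of vertices of colour 2 with three tiles is $n_1+n_4$. So both lengths are determined. If both are positive, the arms start at the same corner of colour 3 exactly when some vertex of that colour has just two tiles. This determines $\Omega$.

## 4. More about the lattice case

From now on $T$ is a lattice triangle. All angles of all quotients are then multiples of $30^\circ$, or all are multiples of $45^\circ$.

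Call a quotient *obtuse* if it has an obtuse corner, and *plain* otherwise. Only obtuse corners can lie above an obtuse corner, so a quotient of a plain surface is plain. The chamber of a plain surface is a rectangle or a lattice triangle. In particular, if $\Omega$ is plain, it is determined by its angles, area and perimeter. So we assume that $\Omega$ and $\Omega'$ are obtuse.

**Lemma 3.** *If $\Omega$ and $\Omega'$ have isometric obtuse quotients, then they are congruent.*

*Proof.* Both are made of the same number $k$ of copies of one chamber $P$, to which Lemma 2 applies. They are congruent except possibly in the following case: $P$ has two sharp sides $a$ and $b$, meeting at an angle $\theta$; $k$ is even; $\Omega$ is the fan ending in two copies of $a$; and $\Omega'$ is the fan ending in two copies of $b$. We show that $P$ is then symmetric about the bisector of $\theta$, which makes the fans congruent.

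Equality of perimeters gives $|a|=|b|$. Let $\alpha$ and $\beta$ be the angles at the far ends of $a$ and $b$. Cancelling the angles common to the two fans leaves $\{\alpha,\alpha,2\beta\}=\{\beta,\beta,2\alpha\}$, with straight angles ignored. Comparing the least elements gives $\alpha=\beta$.

The exterior angles at the remaining corners of $P$ add up to $\theta+2\alpha-180^\circ\le90^\circ$. If there is only one such corner, or two with equal angles, then $P$ is symmetric.

The only other possibilities are the exterior angles $\{30^\circ,60^\circ\}$ and $\{30^\circ,30^\circ,30^\circ\}$. Then $\theta=90^\circ$, and $T$ is the $(90,60,30)$ triangle, with sides $1,\sqrt3,2$, say. In its tiling, one of any two perpendicular lines consists of edges of length $\sqrt3$, and the other of edges of lengths 1 and 2. This contradicts $|a|=|b|$. ∎

To find such quotients we study foldings $Y\to Z$ with $Z$ plain. Let $H$ be the group of such a folding. Each corner of $Z$ has angle $180^\circ/q$ with $q\in\{2,3,4,6\}$, and its rotation $\rho$ has cycles of length at most $q$. The Gauss–Bonnet formula for the disc $Y$ gives, at each corner,

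$$\sum_{\text{cycles of }\rho}\Bigl(1-\frac{\text{length}}{q}\Bigr)\le2. \tag{2}$$

The surface $Y$ is plain exactly when $\rho^q=1$ at every corner. In that case $H$ is a quotient of a plane crystallographic group, and so is solvable.

If $Y$ is obtuse, then some $q$ exceeds 2. So $Z$ is either a lattice triangle or the quotient of an equilateral triangle by its rotations. We write the latter $3{*}3$, in Conway's notation.

Call the folding *tame* if at every corner $\rho$ has order at most $q$.

**Lemma 4.** *If $Y$ is obtuse and $Y\to Z$ is tame, then $H$ is a quotient of one of*

$$D_m\times2\ (m\le6),\quad \mathrm{Sym}(4),\quad \mathrm{Sym}(4)\times2,\quad \mathrm{Alt}(5)\times2$$

*when $Z$ is a triangle, and of $\mathrm{Alt}(4)\times2$ when $Z=3{*}3$. Here $D_m$ is dihedral of order $2m$.*

*Proof.* An obtuse corner gives a cycle of length $m$ with $q/2<m<q$. By tameness this rotation has order exactly $m$. For a triangle, the reciprocals of the three orders then add up to more than 1. So $H$ is a quotient of a finite triangle reflection group, of type $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. For $3{*}3$, the group is generated by an element of order dividing 3 and three commuting reflections that it permutes cyclically. ∎

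For the other foldings we need the following result, conjectured by Giudici, Praeger and Spiga [6].

**Theorem** (Guest and Spiga [10, Theorem 1.1]). *Let $H$ be a finite primitive permutation group with an element having no cycle of length equal to its order. Then for some $m\ge5$, $k\ge1$ and $r\ge1$,*

$$\mathrm{Alt}(m)^r\trianglelefteq H\le\mathrm{Sym}(m)\wr\mathrm{Sym}(r),$$

*acting on $\Delta^r$, where $\Delta$ is the set of $k$-subsets of an $m$-set.*

**Lemma 5.** *If $Y\to Z$ is primitive and not tame, then $H$ is $\mathrm{Alt}(n)$ or $\mathrm{Sym}(n)$ in its natural action, with $n\ge5$.*

*Proof.* Some rotation $\rho=st$ has order greater than $q$, so the theorem applies. We may take $k\le m/2$. Put $d=|\Delta|\ge5$. We use the following fact, which is checked at once:

$(*)$ If any two members of a set of positive integers, equal or not, have least common multiple at most $c$, where $c\le6$, then so does the whole set.

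*Suppose that $r=1$ and $k\ge2$.* Given one or two non-trivial cycles of $\rho$ on the $m$-set, there is a $k$-subset meeting each in a non-empty proper run of consecutive points. The length of its orbit is divisible by the lengths of those cycles. By $(*)$ the order of $\rho$ is at most $q$, a contradiction.

*Suppose that $r\ge3$.* Let $g$ be a power of $\rho^q$ of prime order $p$. It moves only points in cycles of $\rho$ of one length $\ell$, where $(\ell,q)$ is $(2,3)$, $(3,4)$, $(4,6)$ or $(5,6)$. By (2) there are at most 6, 8, 6 or 12 such cycles respectively. So $g$ has at most 12 non-trivial cycles.

But if $g$ preserves each coordinate, it has at least $d^{r-1}\ge25$ non-trivial cycles. If it does not, then $p\le r$ and $g$ fixes at most $d^{r-1}$ points. It then has at least $4d^{r-1}/r>12$ non-trivial cycles.

*Suppose that $r=2$.* We first show that a rotation, at any corner, that swaps the coordinates has order at most the $q$ of that corner. After relabelling, it is $(u,w)\mapsto(w,\sigma u)$. If $\sigma$ were a single cycle, the orbit of $(u,u)$ would have length $2d>6$. So $\sigma$ has several cycles. Points $u,w$ in different cycles, of lengths $\ell,\ell'$, give an orbit of length $2\operatorname{lcm}(\ell,\ell')$. By $(*)$, $\sigma$ has order at most $q/2$, as required.

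Hence our $\rho$ has the form $(\sigma,\tau)$. If $s$ and $t$ both swapped the coordinates, then $\sigma$ and $\tau$ would have the same cycle type, since $s$ inverts $\rho$. Then $(*)$ would again bound the order of $\rho$ by $q$. So neither $s$ nor $t$ swaps them.

Being primitive, $H$ does contain a swap. So $Z$ is not $3{*}3$, and the third reflection of the triangle $Z$ swaps the coordinates. So do the rotations at the other two corners. One of these corners has $q\le3$. Its rotation therefore has order 2 and fixes $d\ge5$ points, contradicting (2).

Thus $r=k=1$. ∎

We return to $\Omega$ and $\Omega'$. For any normal subgroup $K$ of $G$, the quotients $M/AK$ and $M/BK$ form a Sunada pair, since their permutation modules are the $K$-fixed parts of the original ones. Choose $K$ maximal such that

$$W=M/AK\quad\text{and}\quad W'=M/BK$$

are obtuse. Since $X$ is plain, $K\ne G$. By maximality, $G/K$ acts faithfully on the sheets of $W$ and of $W'$.

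From here on we write $G$ for $G/K$ and $M$ for $M/K$. Let $N$ be a minimal normal subgroup of $G$. Let $Z$ and $Z'$ be the quotients of $W$ and $W'$ whose sheets are the $N$-orbits. They are plain, by the choice of $K$. The $N$-orbits in $W$ and $W'$ all have the same size, which exceeds 1.

The case of abelian $N$ is left to the next section. Here we suppose that $N=S_1\times\dots\times S_j$, where the factors are copies of a non-abelian simple group $S$ and are permuted transitively by $G$.

Choose $Y$ between $W$ and $Z$ with $Y\to Z$ primitive of degree $n>1$. Its group $H$ contains a transitive normal image of $N$. So $H$ is not solvable, and $Y$ is obtuse. By Lemmas 4 and 5 there are two possibilities:

- $S=\mathrm{Alt}(n)$, acting naturally;
- $H=S=\mathrm{Alt}(5)$ with $n=6$ or $10$, where $Z$ is the $(90,60,30)$ triangle and the rotations have orders $2,3,5$.

In both cases $N$ acts on a fibre through a single factor. So the stabilizer $L$ in $N$ of a sheet of $Y$ is the product of a subgroup of index $n$ in one factor with all the other factors. Define $Y'$, $n'$ and $L'$ from $W'$ in the same way.

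We claim that $n=n'$. This is clear unless $S=\mathrm{Alt}(5)$. In that case the $N$-orbits in $W$ have size $ne$, where $e$ is the degree of $W\to Y$. The group $L$ is transitive on a fibre of $W\to Y$, and by Lemma 2 it acts there through a cyclic or dihedral group.

If $n=5$, this group is a quotient of $\mathrm{Alt}(4)$, so $e$ is 1 or 3. Thus $n=5$ exactly when the orbit size is odd.

If $n=6$, the rotations have cycle types $(2,2,1,1)$, $(3,3)$ and $(5,1)$. The two reflections at the right angle generate a four-group, which fixes no sheet because the stabilizers have order 10. So $Y$ has just one non-obtuse corner. By Lemma 2 its chamber has no sharp side, and the group of $\Omega\to Y$ is cyclic. A cyclic quotient of $D_5$ has order at most 2, so the orbit size is 6 or 12. Neither is a multiple of 10. Hence the orbit size determines $n$, proving the claim.

Let $Y_0$ be the surface whose sheets are the $G$-conjugates of $L$, and define $Y_0'$ from $L'$. These are quotients of $Y$ and $Y'$. They are obtuse, because $N$ acts non-trivially on their sheets, so that their groups over $X$ are not solvable. If $L$ and $L'$ are conjugate, then $Y_0$ and $Y_0'$ are isometric, and Lemma 3 finishes the proof.

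Now $S$ has just one conjugacy class of subgroups of index $n$, unless $S=\mathrm{Alt}(6)$, which has two. So suppose that $S=\mathrm{Alt}(6)$ and that $L$ and $L'$ are not conjugate. Then the normalizer of $S_1$ preserves each of the two classes.

Let $Z_0$ be the surface whose sheets are the factors $S_i$. It is a quotient of $Z$, so it is plain. The foldings $Y_0\to Z_0$ and $Y_0'\to Z_0$ have degree 6, and their actions differ by an outer automorphism of $\mathrm{Sym}(6)$. By Lemma 4 the first is not tame. So one of its rotations has order greater than $q$, and hence greater than all its cycle lengths. It must have cycle type $(3,2,1)$, with $q<6$. In the other action this rotation is a 6-cycle, contradicting (1).

This proves the theorem when $N$ is not abelian.

## 5. Special cases

It remains to treat an elementary abelian $p$-group $N$. Here only finitely many shapes can occur at the bottom of the folding, and we list them.

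Consider a folding $Y\to Z_1$ between $W$ and $Z$, with $Y$ obtuse and $Z_1$ plain. The stabilizer in $N$ of a sheet of $Z_1$ is transitive on the fibre above it. So the group $H$ has a regular elementary abelian normal subgroup, and lies in an affine group $\mathrm{AGL}_e(p)$. That group is primitive and is not among the exceptions of Guest and Spiga. So each of its elements has a cycle as long as its order. By (1) the folding is tame, and Lemma 4 applies.

**The case of odd $p$.** Apply this to $W\to Z$ itself. The degree is a power of $p$ dividing $|H|$, so by Lemma 4 it is 3 or 5. If $Z$ were $3{*}3$, then $H$ would have order 3 and $W$ would be plain. So $Z$ is a triangle. Each of its reflections is trivial or is an involution $u\mapsto c-u$ of $\mathbf Z/p$. Two distinct involutions must occur, and their product has order $p$.

If $p=5$, distinct involutions can meet only at a corner of $30^\circ$, so the third reflection is trivial. Thus $W$ is a fan of five triangles.

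If $p=3$ and one reflection is trivial, then $W$ is a fan of three. If none is trivial, then all rotations have order 1 or 3, so an obtuse corner requires $q=4$. Then $Z$ is the $(90,45,45)$ triangle, and its two legs carry the same involution.

The obtuse surfaces so obtained are the following.

| $Z$ | $W$ | Obtuse angles |
|---|---|---|
| $(90,60,30)$ | fan of five about $30^\circ$ | $150,120,120$ |
| $(90,60,30)$ | fan of three about $30^\circ$ | $120$ |
| $(60,60,60)$ | fan of three | $120,120$ |
| $(90,45,45)$ | fan of three about $45^\circ$ | $135$ |
| $(90,45,45)$ | three sheets, both legs glued alike | $135,135$ |

Each is determined by its obtuse angles and its area. So $W$ and $W'$ are isometric, and Lemma 3 applies.

**The case $p=2$.** Split $W\to Z$ into primitive foldings, and let $Y\to Z_1$ be the one that passes from obtuse to plain. By Lemma 4 it has degree 2, or it has degree 4 and $H$ is $\mathrm{Alt}(4)$ or $\mathrm{Sym}(4)$.

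Here too $Z_1$ is not $3{*}3$. In degree 2 its rotation would be trivial. In degree 4 the two reflections at its corner would generate a regular four-group, giving a cone point of angle $240^\circ$, contrary to Lemma 1.

In degree 2, an obtuse corner requires an angle of $60^\circ$ with exactly one of its two sides glued. The opposite side may be glued or not. From the $(90,60,30)$ triangle, the four choices give the following chambers of $Y$:

- the triangle $(120,30,30)$;
- the kite $(120,90,60,90)$;
- the $60^\circ$ rhombus;
- the regular hexagon.

The equilateral triangle gives the last two again.

In degree 4, $H=\mathrm{Sym}(4)$, since it is generated by involutions. The rotations have orders $2,3,3$ or $2,3,4$. The reflections are accordingly

$$(12),(23),(34)\qquad\text{or}\qquad(12),(23),(12)(34).$$

In the first case $Y$ is a strip of four equilateral or four $(90,45,45)$ triangles, since the remaining lattice triangle gives a plain surface. In the second case $Y$ consists of four $(90,60,30)$ or four $(90,45,45)$ triangles, and has a cone point of angle $180^\circ$. In each case the chamber is one of two parallelograms:

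- the one with angle $60^\circ$ and sides in the ratio $2:1$;
- the one with angle $45^\circ$ and sides in the ratio $\sqrt2:1$.

Of these six chambers, only the triangle and the kite have sharp sides. Two triangles make the rhombus. Kites about their $60^\circ$ corner make a fan of two, a fan of three, or the regular hexagon. So, up to scale, $\Omega$ is one of eight polygons: the six chambers and these two fans. The same holds for $\Omega'$.

The angles distinguish these eight polygons, apart from two pairs. The ratio $(\text{perimeter})^2/\text{area}$ distinguishes those. It is $32/\sqrt3$ for the rhombus and $36/\sqrt3$ for the $60^\circ$ parallelogram. It is $8+14/\sqrt3$ for the fan of two kites and $8+16/\sqrt3$ for the fan of three.

Since $\Omega$ and $\Omega'$ have the same angles, area and perimeter, they are congruent. This completes the proof of the theorem. ∎
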